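\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fh}{\mathfrak{h}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\codim}{codim}

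\title[Constant cycle subvarieties of every dimension]{Constant cycle subvarieties of every dimension\\ in Lagrangian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a projective symplectic variety, smooth or singular, with a Lagrangian fibration over $\bP^n$, $n\ge 10$. For every $i\le n$ we construct subvarieties of codimension $i$ in $X$ swept out by constant cycle subvarieties of dimension $i$, each of which lies over a linear subspace of the base. This proves Voisin's conjecture in all codimensions for projective hyper-K\"ahler manifolds of dimension at least $20$ with an isotropic divisor class, whatever their Betti numbers. In codimension one we remove both the fibration and the bound on the dimension: every projective hyper-K\"ahler manifold with $b_2\ge 6$ contains a uniruled divisor.
\end{abstract}

\maketitle

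\section{Introduction}

Lin~\cite{Lin} proved that a projective hyper-K\"ahler manifold with a Lagrangian fibration contains a Lagrangian subvariety which dominates the base and is \emph{constant cycle}, meaning that its points are all rationally equivalent in the ambient variety. The purpose of this note is to extend his theorem from Lagrangian subvarieties to coisotropic subvarieties of every codimension, and from manifolds to singular symplectic varieties.

The question comes from Voisin's proposed splitting of the Bloch--Beilinson filtration on zero-cycles. Write $S_iX$ for the set of points of $X$ whose rational equivalence class contains a subvariety of dimension $i$.

\begin{conj}[{Voisin~\cite[Conjecture 0.4]{Voisin}}]\label{conj}
If $X$ is a projective hyper-K\"ahler manifold of dimension $2n$, then $\dim S_iX=2n-i$ for $0\le i\le n$.
\end{conj}

The inequality $\le$ is \cite[Theorem 1.3]{Voisin}, and Lin's theorem is the case $i=n$ for fibered manifolds. For the other values of $i$ the conjecture has been verified on explicit models. These include Hilbert schemes of K3 surfaces and the Lehn--Lehn--Sorger--van Straten eightfolds~\cite{Voisin}, generalized Kummer varieties~\cite{LinKum}, and moduli spaces of sheaves on K3 surfaces~\cite{SYZ}. See also~\cite{MPP} for sheaves on abelian surfaces. Our construction uses no model.

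A \emph{symplectic variety} is a normal projective variety $X$ with a holomorphic symplectic form $\sigma$ on $X_{\rm reg}$ that extends to a resolution $\tilde X$. Rational equivalence of points of $X_{\rm reg}$ is taken in $\tilde X$, which is stronger than taking it in $X$. A subvariety meeting $X_{\rm reg}$ is constant cycle if its points in $X_{\rm reg}$ are all equivalent. A \emph{Lagrangian fibration} is a surjective morphism whose general fiber is a connected Lagrangian submanifold of $X_{\rm reg}$. The main result is proved in Section~\ref{sec-constr}.

\begin{thm}\label{thm-main}
Let $X$ be a symplectic variety and $\pi:X\to\bP^n$ a Lagrangian fibration, with $n\ge10$. For every $0\le i\le n$ there is an irreducible subvariety $Z\subset X$ of codimension $i$, dominating $\bP^n$, with the following property. A general point of $Z$ lies on a constant cycle subvariety $K\subset Z$ of dimension $i$, and $\pi(K)$ is a linear subspace of dimension $i$. The union of all such $Z$ is dense in $X$ for the Euclidean topology.
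\end{thm}

Nothing is assumed about the singularities of $X$, its Betti numbers, its singular fibers or the existence of a section. For $i=n$ we recover the subvarieties of~\cite{Lin}.

Two recent theorems show that fibrations over $\bP^n$ are the general case for manifolds. A nonzero nef class on a hyper-K\"ahler manifold which is isotropic for the Beauville--Bogomolov form $q$ defines a Lagrangian fibration~\cite{EM,OAI2}. The normal base of such a fibration is $\bP^n$~\cite{OAI1}; for smooth bases this is due to Hwang~\cite{Hwang}. Theorem~\ref{thm-main} does not depend on these results. They are used in the next corollary and in Theorem~\ref{thm-div}.

\begin{cor}\label{cor}
Conjecture~\ref{conj} holds for every projective hyper-K\"ahler manifold of dimension at least $20$ whose N\'eron--Severi group contains a nonzero isotropic class.
\end{cor}

The subvarieties $K$ come from sections of the fibration over lines of $\bP^n$. To find enough sections we need the following result, proved in Section~\ref{sec-mon}. Let $V$ be the local system formed by the first rational cohomology of the smooth fibers. Let $\cG$ be the identity component of its algebraic monodromy group. Let $\Delta\subset\bP^n$ be the union of the prime divisors around which $V$ has nontrivial monodromy.

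\begin{thm}\label{thm-mon}
Under the assumptions of Theorem~\ref{thm-main}, $\Delta$ is not a union of hyperplanes. If $\cG$ acts reducibly on $V_\bC$, then the monodromy around some component of $\Delta$ of degree at least $2$ has the eigenvalue $-1$.
\end{thm}

Earlier results on this monodromy are due to Bakker--Schnell~\cite{BS} and Varvak~\cite{Varvak}. For a related use of curves in large dimension, to recognize $K3^{[n]}$-type when $b_2=23$, see~\cite{b2}.

Theorem~\ref{thm-main} falls short of Conjecture~\ref{conj} for all Lagrangian fibrations, since we do not treat $n\le 9$. The main obstacle is that the sections over a line may be permuted by an exceptional reflection or rotation group of rank between $n-1$ and $8$. In codimension one we can dispense with this bound, and with the fibration itself.

\begin{thm}\label{thm-div}
Let $X$ be a projective hyper-K\"ahler manifold with $b_2(X)\ge 6$. Every ample class on $X$ has a multiple which is represented by an effective divisor with uniruled components. In particular Conjecture~\ref{conj} holds for $X$ and $i=1$.
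\end{thm}

The proof, in Section~\ref{sec-div}, follows the deformation method of Bogomolov--Mumford and Mori--Mukai, in the form used by Charles, Mongardi and Pacienza~\cite{CMP} for $K3^{[n]}$-type. The special fiber we use is a manifold with two Lagrangian fibrations.

\section{Monodromy of Lagrangian fibrations over projective space}\label{sec-mon}

In this section and the next, $\pi:X\to B=\bP^n$ is as in Theorem~\ref{thm-main}. Let $B^\circ\subset B$ be the open set over which $\pi$ is smooth. Let $\cA\to B^\circ$ be the relative Albanese scheme, with fibers $A_b$. A relatively ample class gives a polarization $Q$ of $V$, by which we identify $V$ with its dual. We write $\Pi$ for the monodromy group, and $j_*V$ for the direct image of $V$ on $B$ or on a line. The group $\Pi$ is generated by the local monodromies around $\Delta$, and $\cA$ extends over $B\setminus\Delta$. We begin with three standard facts.

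\smallskip\noindent\emph{The Hodge bundle.}
The form $\sigma$ identifies $\Lie\cA$ with $\Omega_{B^\circ}$, and $F^1V$ with $T_{B^\circ}$. A flat section $\gamma$ of $V_\bC$ then defines a closed $1$-form $\omega_\gamma$. Let $t$ be an equation of $\Delta$ at a smooth point. After a base change $t=w^m$, the family extends to a semi-abelian scheme $\cA'$, and
\begin{equation}\label{eq-lie}
\Omega_B=(\Lie\cA')^{\mu_m}.
\end{equation}
Equivalently, $T_B$ is the upper canonical extension of $F^1V$.

For smooth $X$ this follows from Matsushita's isomorphism $R^1\pi_*\cO_X\simeq\Omega_B$~\cite{Mat05}, which is local on $B$~\cite{Schnell}, and from \cite[II, Theorem 2.6]{Kollar}. In general, replace $X$ by a $\bQ$-factorial terminalization. Its singular locus has codimension at least $4$~\cite{Nam} and is stratified by symplectic Poisson subvarieties~\cite{Kal}. Functions from $B$ Poisson commute, so a stratum of dimension $2k$ has image of dimension at most $k\le n-2$. Thus the total space is smooth over the complement of a subset of codimension two, which suffices.

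\smallskip\noindent\emph{The Hodge norm.}
Suppose that the family has semi-abelian reduction along a normal crossing divisor in a polydisc. Then the holomorphic sections of its Lie algebra are exactly the sections of locally bounded Hodge norm. Also $\log\|\eta\|$ is plurisubharmonic for every holomorphic form $\eta$ on an open subset of $B\setminus\Delta$. By the extension theorems for plurisubharmonic functions, the following holds. Multiply a local holomorphic form on $B$ by rational powers of equations of components of $\Delta$. If the result has bounded norm near each smooth point of $\Delta$, then its norm is locally bounded everywhere.

\smallskip\noindent\emph{Areas.}
Let $\varpi$ be the K\"ahler form of the Hodge metric on $T_{B\setminus\Delta}$. The form $\varpi^n$ is proportional to $\pi_*(\sigma\wedge\bar\sigma)^n$, so it is integrable. Moreover,
\begin{equation}\label{eq-area}
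\textstyle\int_\ell\varpi \text{ is positive and independent of the line }\ell\text{ meeting }B^\circ .
\end{equation}
Indeed, the second direct image of $\cO_{\tilde X}$ on $B$ is torsion free~\cite[I]{Kollar}, so $\bar\sigma$ maps to zero in it. As in~\cite{Mat00}, $\sigma$ therefore vanishes on a resolution of each fiber of $\tilde X\to B$. By mixed Hodge theory it vanishes in the cohomology of the fiber. So $\sigma$ defines a class in $H^1(B,j_*V_\bC)$. The area of $\ell$ is a fixed multiple of the degree on $\ell$ of $Q(\sigma,\bar\sigma)\in H^2(B,\bC)$.

\smallskip
The first assertion of the next lemma is known; see \cite[Remark 6.8]{BS} and \cite[\S3]{Varvak}.

\begin{lem}\label{lem-local}
Let $g$ be the monodromy around a component $D$ of $\Delta$, and put $V'=(g-1)V$. Either $g$ is a transvection, or $V=V^g\oplus V'$ with $\dim V'=2$.

Moreover, there is $\beta\in(0,1]$ such that $e^{2\pi i\beta}$ is an eigenvalue of $g|_{V'}$ and $e=t^{\beta-1}dt$ is a section of $\Lie\cA'$. Along $D$, this section generates the Lie algebra of a one-dimensional semi-abelian subscheme $E\subset\cA'|_D$. Finally, $t^{1-\beta}\Lie\cA'$ is contained in the pullback of $\Omega_B$.
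\end{lem}

\begin{proof}
For $\alpha\in(0,1]$, let $V_\alpha$ be the generalized eigenspace of $g$ for $e^{2\pi i\alpha}$. Let $2\pi iN$ be the logarithm of the unipotent part of $g$, so that $N^2=0$. The forms $\eta_\gamma=\omega_\gamma-\log t\cdot\omega_{N\gamma}$ generate $\Lie\cA'$. The space $V'_\bC=NV_1\oplus\bigoplus_{\alpha<1}V_\alpha$ is a substructure of the limit mixed Hodge structure. Hence the $\eta_\gamma$ with $\gamma\in V'_\bC$ generate along $D$ the Lie algebra of a semi-abelian subscheme $E$, and
\[
\dim E=\dim NV_1+\tfrac12\textstyle\sum_{\alpha<1}\dim V_\alpha>0 .
\]
Choose $\gamma_1,\dots,\gamma_n$, each in some $V_\alpha$, so that the $\eta_{\gamma_k}$ form a frame and the first $\dim E$ of the $\gamma_k$ lie in $V'_\bC$. For $\gamma\in V_\alpha$ put $\tilde\eta_\gamma=t^{1-\alpha}\eta_\gamma$. By~\eqref{eq-lie}, the $\tilde\eta_{\gamma_k}$ form a frame of $\Omega_B$. The equation $d\omega_\gamma=0$ gives
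\[
d\tilde\eta_\gamma+\frac{dt}{t}\wedge\tilde\eta_{(\alpha-1+N)\gamma}=0 .
\]
So for $\gamma\in V'_\bC\cap V_\alpha$ the form $\tilde\eta_\gamma$ is proportional to $dt$ along $D$. Therefore $\dim E=1$. All the assertions follow, with $\beta$ defined by $\gamma_1\in V_\beta$.
\end{proof}

\begin{pro}\label{pro-arr}
The divisor $\Delta$ is not a union of hyperplanes.
\end{pro}

\begin{proof}
It is nonempty, because $H^1(B,j_*V_\bC)\ne0$ by~\eqref{eq-area}. Suppose it is a union of hyperplanes. Let $D$ be one of them and let $D^\circ\subset D$ be the complement of the others.

In an affine chart, take an affine-linear equation $t$ of $D$. The generator $e$ of $\Lie E$ presents $E$ as $\bC/\Lambda$, with $\Lambda$ discrete of rank one or two. Let $g_2,g_3$ be the Weierstrass invariants of $\Lambda$. A change of chart multiplies $t$ by a ratio $u$ of linear forms, and $e$ by $u^\beta$. So $g_k$ is a section of $\cO_D(2k\beta)$ over $D^\circ$, and it is zero unless $2k\beta\in\bZ$.

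Let $b$ be any point of $D$, and let $s\mapsto b+sx$ be a line in $D$ meeting $D^\circ$. We claim that
\begin{equation}\label{eq-c}
c:=\min\bigl(\tfrac14\ord_{s=0}g_2,\ \tfrac16\ord_{s=0}g_3\bigr)\quad\text{satisfies}\quad 0\le c<\beta .
\end{equation}
Choose a general constant vector $v$ with $dt(v)=1$, and map a small bidisc to $B$ by $(s,y)\mapsto b+s(x+yv)$. Since $\Delta$ is a union of hyperplanes, its preimage is $\{sy=0\}$. After extracting roots of $s$ and $y$, the family extends to a semi-abelian scheme $\cA''$. The closure of $E$ over $\{y=0\}$ has a semi-abelian identity component; let $e_0$ generate its Lie algebra. The invariants of $(E,e_0)$ are holomorphic and do not both vanish at $s=0$. So we may normalize $e_0$ so that $e=s^ce_0$ on $\{y=0\}$. The norm of $e$ is locally bounded, so $e$ is a section of $\Lie\cA''$. Hence $c\ge0$.

Extend $e_0$ to a section of $\Lie\cA''$ and put $\xi=sy^{1-\beta}v$. For $s\ne0$, the function $\langle\xi,e_0\rangle$ is holomorphic in a root of $y$ by Lemma~\ref{lem-local}. Its value at $y=0$ is $s^{\beta-c}$, because $\langle\xi,e\rangle=s^\beta$. As $s\to0$, the discs $\{s=\text{const}\}$ shrink to $b$, and the lines containing them converge to a line meeting $B^\circ$. By~\eqref{eq-area} and Fatou's lemma, their areas $\int\|sv\|^2\,|dy|^2$ tend to zero. Since $e_0$ has bounded norm, $\langle\xi,e_0\rangle$ tends to zero in $L^2$, and so does its value at $y=0$. This proves~\eqref{eq-c}.

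As $c\ge0$, the $g_k$ are homogeneous polynomials on $D$. Put $\delta=g_2^3-27g_3^2$ if $E$ is an elliptic curve, and $\delta=g_2$ if $E$ is a torus. Then $\delta$ has no zero on $D^\circ$, so it is a product of linear forms. At most nine of these are distinct. This is clear if $E$ is a torus or if $\beta\le3/4$. Otherwise $3/4<\beta<1$, so $g_2=0$ and $\deg g_3\le5$.

Since $\dim D\ge9$, these linear forms have a common zero $b$. On a general line of $D$ through $b$, the functions $s^{-2k\beta}g_k$ are polynomials in $1/s$, and the corresponding value of $\delta$ is a nonzero constant. These polynomials are therefore constant. In the elliptic case the reason is that $\bC$ has no nonconstant polynomial map to a curve of genus one. In the toric case it is that $g_2^3=27g_3^2$. Thus $c=\beta$, contradicting~\eqref{eq-c}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-mon}]
It remains to prove the second assertion, so assume that $\cG$ acts reducibly. We first construct a transitive action of $\Pi$ on a finite set of at least $n$ elements with the following property: each local monodromy acts trivially or by a transposition, and in the second case it has the eigenvalue $-1$ on $V$.

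Suppose that $V_\bC$ is reducible under $\Pi$. By Deligne's semisimplicity theorem, it has a nontrivial flat idempotent of Hodge type $(0,0)$. By~\eqref{eq-lie}, this induces endomorphisms of the simple bundles $T_B$ and $\Omega_B$. So it is the projector onto $V^{1,0}$ or onto $V^{0,1}$. Hence the Hodge decomposition is flat, $\Pi$ is finite, and $V^{1,0}$ is irreducible. The same argument shows in all cases that
\begin{equation}\label{eq-irr}
V\text{ has no nonzero proper rational subvariation of Hodge structure.}
\end{equation}
By Lemma~\ref{lem-local}, $\Pi$ is generated by complex reflections of $V^{1,0}$. In rank $n\ge9$, the Shephard--Todd classification leaves only $\mathfrak S_{n+1}$ and the groups $G(m,p,n)$. Their natural permutation actions have the required property.

Suppose now that $V_\bC$ is irreducible under $\Pi$. Then $\Pi$ is infinite, so $\cG$ is a nontrivial semisimple group. Assume that $V_\bC=W\otimes M$ is $\cG$-isotypic, with $W$ irreducible and $\dim M\ge 2$. Then $\Pi$ acts by tensor products $g'\otimes g''$. For some local monodromy $g''$ is not scalar, and for it $\rk(g-1)\ge\dim W$. For some local monodromy $g'$ is not scalar, and for it $\rk(g-1)\ge\dim M$. Lemma~\ref{lem-local} gives $2n\le4$, which is false.

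So there are several isotypic components, of a common dimension $d\ge2$, and $\Pi$ permutes them transitively. An element with a cycle of length $k$ has $\rk(g-1)\ge(k-1)d$. Hence $d=2$, and local monodromies act trivially or by transpositions. If $g$ exchanges two components, its spectrum on their sum contains $1$ and is stable under change of sign. This completes the construction.

Assume now that all components of $\Delta$ with eigenvalue $-1$ are hyperplanes $\{t_a=0\}$. They have $\beta=1/2$. So in local coordinates $\|dz_1\wedge\dots\wedge dz_n\|\le C\prod|t_a|^{1/2}$. As $\varpi^n$ is integrable, $\prod|t_a|^{-1}$ is locally integrable. Thus a linear subspace of codimension two lies on at most three of these hyperplanes.

Over a general plane, our action defines an irreducible normal finite cover of degree at least $3$. It is simply branched along lines, with at most three through any point. At a double point the two transpositions commute. At a triple point, the product of the three is central in the group they generate. This fails if they generate $\mathfrak S_3$, $\mathfrak S_3\times\mathfrak S_2$ or $\mathfrak S_4$, so they commute as well. Hence all local degrees of the cover are at most $2$. But the preimage of a branch line is ample, hence connected. Its ramified component therefore meets another component, at a point of local degree at least $3$. This is a contradiction.
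\end{proof}

\section{Construction of constant cycle subvarieties from sections over lines}\label{sec-constr}

A \emph{section over a line} $\ell$ meeting $B^\circ$ means an algebraic section of $\cA$ over $\ell\cap B^\circ$. Rational sections of an abelian scheme over a smooth base are regular. So when the line specializes to another line meeting $B^\circ$, sections specialize to sections. Let $P_b\simeq\bP^{n-1}$ be the space of lines through $b$. The main step towards Theorem~\ref{thm-main} is the following.

\begin{pro}\label{pro-Y}
There is an irreducible closed subvariety $Y\subset\cA$ of dimension at least $n+1$, dominating $B^\circ$, with the following property. For each $y\in Y\cap A_b$, there is a hypersurface in $P_b$ such that each of its lines carries a section which passes through $y$ and lies in $Y$.
\end{pro}

By specialization, it is enough to produce an algebraic family of sections which has this property at a general point of $Y$.

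Let $G$ be the Grassmannian of lines. Let $G^\circ\subset G$ consist of the lines meeting $\Delta$ transversally at smooth points. By Zucker~\cite{Zucker}, the groups $\bH_\ell=H^1(\ell,j_*V)$ form a polarized variation of Hodge structure of weight two on $G^\circ$, and
\[
F^2\bH_\ell=H^0(\ell,T_B\otimes K_\ell)=H^0\bigl(\bP^1,\cO\oplus\cO(-1)^{n-1}\bigr).
\]
This line is spanned by the restriction of $\sigma$, which is flat. So the monodromy group $\Gamma$ of $\bH$ is finite, and $\fh=(\bH^\Gamma)^\perp$ is of type $(1,1)$. By the theorem on normal functions~\cite[\S9]{Zucker}, each element of $\fh$ has a multiple which is the class of a section over $\ell$. For general $\ell$ this section is unique up to torsion, since $V^\Pi=0$ by~\eqref{eq-irr}.

Let $\tilde G\to G$ be the normal finite cover with group $\Gamma$ that trivializes $\bH$. For $\lambda$ in a suitable $\Gamma$-stable lattice $\fh_\bZ\subset\fh$, we obtain sections $s_\lambda$ over the line parametrized by the generic point of $\tilde G$. They depend additively and equivariantly on $\lambda$.

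\begin{lem}\label{lem-PL}
Let $D$ be a component of $\Delta$ of degree at least $2$, with local monodromy $g$.
\begin{enumerate}[i)]
\item If $-1$ is an eigenvalue of $g$, then Proposition~\ref{pro-Y} holds.
\item Otherwise, $\Gamma$ contains a reflection, or a rotation of order at least $3$ whose fixed space has codimension two.
\end{enumerate}
\end{lem}

\begin{proof}
This is a Picard--Lefschetz argument. Let $\ell_0$ be a general tangent line to $D$. On nearby lines $\ell$, consider a small disc $U$ on which $t=z^2-\epsilon$. Let $\tau\in\Gamma$ be the monodromy as $\epsilon$ turns around $0$. Then
\[
\tau-1=\iota\circ\var\circ\,\iota^*,
\]
where $\iota:H^1_c(U,j_*V)\to\bH_\ell$ is the natural map, its transpose $\iota^*$ is the restriction to $U$, and $\var$ is the variation. By the Thom--Sebastiani formula, $H^1(U,j_*V)\simeq V'$, with monodromy $-g$.

In case ii), the map $\iota^*\iota\var=-g-1$ is invertible. So $\tau-1$ has rank $\dim V'$, and the nontrivial eigenvalues of $\tau$ are those of $-g|_{V'}$. By Lemma~\ref{lem-local}, they are either a single $-1$ or a pair of non-real roots of unity.

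In case i), $\tau$ is unipotent and of finite order, so $\tau=1$. The local system $V'$ is an extension of two copies of the local system of $\sqrt t$. For the latter, $\var$ is the variation of a node of a curve, which is an isomorphism. Hence $\var$ is an isomorphism, and $\iota$ cannot be injective. The kernel of $\iota$ is a quotient of $H^0(\ell\setminus U,j_*V)$. So $V$ has nonzero invariants on $\ell_0$. By the theorem of the fixed part, $\cA|_{\ell_0}$ has a nonzero constant abelian subscheme.

These subschemes form an algebraic family over a dense open subset of the variety of tangent lines. Let $Y$ be the closure of their union. For general $b$, the tangent lines through $b$ form a hypersurface in $P_b$. Along each of its components the constant subvariety of $A_b$ does not move, since $A_b$ has only countably many abelian subvarieties. So $Y$ and the constant sections have the required property.
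\end{proof}

By Theorem~\ref{thm-mon}, it remains to prove Proposition~\ref{pro-Y} when \emph{$\cG$ acts irreducibly on $V_\bC$ and $\Gamma$ contains an element $\tau$ as in Lemma~\ref{lem-PL} ii)}. We assume this in the next three lemmas. Then $A_b$ is simple for very general $b$. Also $-1\in\cG$, as for any irreducible symplectic representation of a connected semisimple group.

\begin{lem}\label{lem-group}
There is a nonzero subspace $W\subset\fh_\bR$ whose distinct $\Gamma$-translates are in direct sum and which satisfies one of the following conditions.
\begin{enumerate}[i)]
\item $\dim W\le8$.
\item $W$ is spanned by vectors $e_0,\dots,e_k\in\fh_\bZ$ forming a regular simplex centered at $0$. The stabilizer of $W$ permutes them up to a common sign.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Gamma_0$ be generated by the conjugates of $\tau$. Each conjugate acts nontrivially on exactly one irreducible constituent of $\fh_\bR$ under $\Gamma_0$. So the nontrivial constituents are pairwise non-isomorphic, and $\Gamma$ permutes them. They are rational, being spanned by images of conjugates of $\tau-1$. Let $\fh_1$ be one of them. If $\dim\fh_1\le8$, take $W=\fh_1$.

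Otherwise we use the classifications of Coxeter, Shephard--Todd, and Lange--Mikha\^ilova \cite[Theorem 1]{LM}. In dimension greater than $8$, an irreducible finite real group generated by reflections, or by rotations, is one of the following:
\begin{itemize}
\item $\mathfrak S_{k+1}$ or $\mathfrak A_{k+1}$ in the standard representation;
\item $W(B_k)$, $W(D_k)$, their rotation subgroups, a group $G(m,p,k)$ with $m\ge3$, or the extension of such a group by the complex conjugation of two coordinates;
\item the unitary reflection group $G_{33}$ or $G_{34}$.
\end{itemize}
The last two do not occur here, since all their rotations have order two. In the first case the normalizer in the orthogonal group is $\pm\mathfrak S_{k+1}$, so $W=\fh_1$ satisfies ii). In the second case the solvable radical is the subgroup preserving each coordinate line or plane, and these are its isotypic components. We take one of them for $W$.
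\end{proof}

For general $b$, let $\tilde P\subset\tilde G$ be the preimage of $P_b$. It is normal, and we claim that it is connected. Consider the irreducible variety of pairs $(b,\tilde\ell)\in B\times\tilde G$ with $b\in\ell$. Every point outside the singular locus of $\Delta$ lies on a line of $G^\circ$. So the Stein factorization of the projection to $B$ is \'etale in codimension one, hence trivial.

Evaluating $s_\lambda$ at $b$ gives a rational map $x_\lambda:\tilde P\dashrightarrow A_b$.

\begin{lem}\label{lem-morph}
For general $b$ and $\lambda\ne0$, the map $x_\lambda$ is a nonconstant morphism.
\end{lem}

\begin{proof}
We may take $b$ very general. If $x_\lambda$ were constant, then $s_\lambda$, and hence $\lambda$, would be $\Gamma$-invariant.

If $x_\lambda$ were not a morphism, its graph would have a fiber of positive dimension over $\tilde P$. By specialization, some line $\ell$ through $b$ would carry uncountably many sections. By the Lang--N\'eron theorem, $\cA|_\ell$ would have a nonzero constant part. As $A_b$ is simple, $V|_\ell$ would be trivial. Then $H^1(\ell,j_*V)=0$ and $\ell$ has area zero, contradicting~\eqref{eq-area}.
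\end{proof}

From now on we write $V$ also for $H^1(A_b,\bC)$. Put $v(\lambda)=x_\lambda^*v\in H^1(\tilde P,\bC)$, and extend this linearly to $\lambda\in\fh_\bR$. By Lemma~\ref{lem-morph}, the map $v\mapsto v(\lambda)$ is nonzero for rational $\lambda\ne0$, hence for real $\lambda\ne0$. Its kernel is $\Pi$-invariant, so it is injective.

Let $H$ be the pullback to $\tilde P$ of the hyperplane class of $P_b$. We compute in the intersection cohomology $IH^*(\tilde P,\bC)$. It is a module over $H^*(\tilde P,\bC)$, contains $H^1(\tilde P,\bC)$, and satisfies hard Lefschetz for $H$. Let $\Gamma'$ be the stabilizer of $W$, and put
\[
\cM^q=\Hom_{\Gamma'}\bigl(W,IH^q(\tilde P,\bC)\bigr).
\]
Thus $V\subset\cM^1$. As $b$ varies in a dense Zariski open set, these groups form local systems, and the products are flat.

\begin{lem}\label{lem-key}
Every flat map $V^{\otimes3}\to\cM^3$ takes values in $H\cdot V$.
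\end{lem}

\begin{proof}
Let $\mathbf U\subset\bH_\bC$ be the sum of the translates of $W_\bC$. It is self-dual and induced from $W_\bC$, so $\cM^3=IH^3(P_b,\mathbf U)$. The blow-up $\mathrm{Bl}_bB$ is a $\bP^1$-bundle over $P_b$. By the decomposition theorem for this bundle, $\cM^3$ is a subquotient of
\[
IH^4(\mathrm{Bl}_bB,V)=IH^4(B,V)\oplus V_b ,
\]
compatibly with the monodromy in $b$. The first summand does not depend on $b$. So $\cM^3/(H\cdot V)$ has only trivial composition factors. Since $-1\in\cG$, the representation $V^{\otimes3}$ has none.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro-Y}]
We first show that for some nonzero $\lambda\in\fh_\bR$,
\begin{equation}\label{eq-rank1}
v(\lambda)\wedge w(\lambda)=0\qquad\text{for all }v,w\in V^{1,0},
\end{equation}
as holomorphic forms on a resolution of $\tilde P$.

In case i) of Lemma~\ref{lem-group}, let $(e_a)$ be an orthonormal basis of $W$. In case ii), let it be the given simplex. Write $v_a=v(e_a)$ and
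\[
\phi(v,w)=\sum_av_aw_a\in H^2(\tilde P,\bC)^{\Gamma'} .
\]
By Lemma~\ref{lem-key}, there are endomorphisms $M_{v,w}$ of $V$ such that $\phi(v,w)\,u=H\cdot M_{v,w}u$. They commute with one another, because the classes $\phi(v,w)$ commute and $H^2$ is injective on $IH^1$. Their span is normalized by $\cG$. The connected group $\cG$ preserves each of their finitely many common eigenspaces, so the $M_{v,w}$ are scalars. The scalar is an invariant bilinear form in $(v,w)$. Hence there is a constant $s$ with
\begin{equation}\label{eq-s}
\phi(v,w)\,u_a=s\,Q(v,w)\,Hu_a\qquad\text{for all }u,v,w\in V\text{ and all }a .
\end{equation}

\emph{Suppose that $s=0$.} Then $\phi(v,\bar v)\phi(w,\bar w)H^{n-3}=0$. For $v,w\in V^{1,0}$, this number is, up to sign, the sum over $a,a'$ of the squared $L^2$ norms of the forms $v_a\wedge w_{a'}$. This gives~\eqref{eq-rank1}.

\emph{Suppose that $s\ne0$.} Choose $v,w$ with $Q(v,w)\ne0$. By~\eqref{eq-s} and hard Lefschetz, $\phi(v,w)^{n-2}v_a\ne0$. Each term of this product contains $n-1$ anticommuting factors from $v(W)$. So $\dim W\ge n-1\ge9$, and we are in case ii).

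Put $\mu(v,w,u)=\frac1{k+1}\sum_av_aw_au_a$. The assignment $e_a\mapsto v_aw_au_a-\mu(v,w,u)$ is an element of $\cM^3$. By Lemma~\ref{lem-key}, there is a flat map $m:\bigwedge^3V\to V$ with
\begin{equation}\label{eq-m}
v_aw_au_a=\mu(v,w,u)+H\,m(v,w,u)_a .
\end{equation}
Multiply by $t_az_a$, where $t,z\in V$, and sum over $a$. Using~\eqref{eq-s} we find
\begin{equation}\label{eq-five}
\sum_av_aw_au_at_az_a=H\Bigl(s\,Q(t,z)\,\mu(v,w,u)+(k+1)\,\mu\bigl(m(v,w,u),t,z\bigr)\Bigr).
\end{equation}
If $v,w,u\in V^{1,0}$, then $m(v,w,u)=0$, because $H\cdot V$ has no component of type $(3,0)$. Taking $t=v$ and $z=\bar v$ in~\eqref{eq-five} gives $H\mu(v,w,u)=0$. Since $H$ is injective on $IH^3$, we get $v_aw_au_a=0$. So the image of each $x_{e_a}$ has dimension at most two. Consequently $v_aw_au_at_az_a=0$ for arbitrary $v,w,u,t,z\in V$.

Assume that $m\ne0$, so that $m$ is surjective. Then~\eqref{eq-five} shows that $\mu(y,t,z)=0$ whenever $Q(t,z)=0$. Every three-dimensional subspace of $V$ contains an isotropic plane, so $\mu=0$. Applying~\eqref{eq-m} twice now gives $H^2m(m(v,w,u),t,z)=0$. By surjectivity $m=0$, a contradiction.

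Hence $m=0$. As $\sum_a\bar w_a=0$, equation~\eqref{eq-m} gives $\sum_av_aw_a\bar v_a\bar w_a=0$. This implies~\eqref{eq-rank1} as in the first case.

By the Castelnuovo--de Franchis theorem, a resolution of $\tilde P$ has a fibration $f$ over a curve $C$ with $v(\lambda)\in f^*H^1(C,\bC)$ for all $v\in V^{1,0}$. By conjugation the same holds for all $v\in V$. This is a linear condition on $\lambda$ defined over $\bQ$, so it holds for some nonzero $\lambda\in\fh_\bZ$. For this $\lambda$, the image of $x_\lambda$ is a curve. By countability, a single $\lambda$ works for general $b$.

The sections $s_\lambda$ therefore sweep out an irreducible subvariety $Y\subset\cA$ of dimension $n+1$. The fibers of $x_\lambda$ project to the required hypersurfaces in $P_b$.
\end{proof}

We recall a consequence of Mumford's theorem; see \cite[Lemma 1.1 and Theorem 1.3]{Voisin}. Let $Z\subset X$ be irreducible and meet $X_{\rm reg}$. Suppose that a very general point of $Z$ lies on an irreducible constant cycle subvariety $K\subset Z$ of dimension at least $i$. Then $K$ is tangent to the kernel of $\sigma|_Z$. So $\codim Z\ge i$. If equality holds, $K$ is the closure of a leaf of the characteristic foliation, and $\dim K=i$.

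\begin{proof}[Proof of Theorem~\ref{thm-main}]
We pass from $\cA$ to $X$ as in~\cite{Lin}. Let $h$ be an ample divisor on $X$ and let $d$ be the degree of $h^n$ on a fiber $X_b$. Sending $x\in X_b$ to the Albanese image of $d[x]-h^n|_{X_b}$ defines a finite \'etale map
\[
\varphi:\pi^{-1}(B^\circ)\to\cA .
\]
Two points in a fiber of $\varphi$ differ by a torsion point of $A_b$. Since $V^\Pi=0$, we have $h^{1,0}(\tilde X)=0$. Roitman's theorem, applied to $X_b$ and to $\tilde X$, shows that these two points are rationally equivalent. The fibers of $\varphi$ over the points of a section over a line are zero-cycles parametrized by a rational curve. As $\CH_0(\tilde X)$ is torsion free, the preimage of the section is constant cycle. The same then holds for any union of sections through a common point.

Let $Y$ be as in Proposition~\ref{pro-Y}. Through each point of $\varphi^{-1}(Y)$ passes a constant cycle subvariety of dimension $n-1$. Hence $\dim Y=n+1$, and $Y_b=Y\cap A_b$ is a curve for general $b$. By~\eqref{eq-irr}, the differences of points lying on a common component of $Y_b$ generate $A_b$. No proper subvariety of $A_b$ is stable under all these differences. By induction, the sum of $r$ copies of $Y_b$ has dimension $r$ for every $r\le n$.

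The case $i=0$ is trivial, so let $r=n-i\le n-1$. Let $Y^{(r)}\subset\cA$ be the fiberwise sum of $r$ copies of $Y$; for $r=0$ it is the zero section. Let $Z'$ be a component of $Y^{(r)}$ of dimension $n+r$ dominating $B^\circ$. Let $z=y_1+\dots+y_r$ be a general point of $Z'$, lying over $b$. The $r$ hypersurfaces of $P_b$ attached to $y_1,\dots,y_r$ meet in dimension at least $n-1-r=i-1$. Over each line in their intersection, we add the corresponding sections. The sum passes through $z$ and lies in $Y^{(r)}$, hence in $Z'$.

There are only countably many algebraic families of sections. So some of these sums form an irreducible family sweeping out a subvariety $K'\subset Z'$ through $z$, of dimension at least $i$. The closure of its image in $B$ is a cone with vertex $b$.

Let $Z$ be the closure of a component of $\varphi^{-1}(Z')$. It has codimension $i$ and dominates $B$. A general point $x\in Z$ lies on the closure $K\subset Z$ of a component of $\varphi^{-1}(K')$, where $z=\varphi(x)$. This $K$ is constant cycle. By the result recalled above, it is the closure of the characteristic leaf through $x$, of dimension $i$. So $\pi(K)$ is a cone with vertex at each of its general points, and is therefore a linear subspace. It has dimension $i$, since it contains an $(i-1)$-dimensional family of lines through $b$.

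The argument applies equally to every positive multiple of $\varphi$. The union of the resulting subvarieties is dense, because torsion points are dense in $A_b$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By results of Markman and Matsushita (see~\cite{Riess}), $X$ is birational to a projective hyper-K\"ahler manifold $X'$ with a nonzero nef isotropic class. By~\cite{EM,OAI2,OAI1}, $X'$ has a Lagrangian fibration over $\bP^n$. By density, some subvariety $Z$ of Theorem~\ref{thm-main} meets the open set on which $X'$ and $X$ are isomorphic. Its strict transform lies in $S_iX$, since $\CH_0$ is a birational invariant.
\end{proof}

\section{Uniruled divisors from pairs of Lagrangian fibrations}\label{sec-div}

Here $X$ is a projective hyper-K\"ahler manifold of any dimension $2n$, with $b_2\ge6$. We identify $H_2(X,\bQ)$ with $H^2(X,\bQ)$ by means of $q$, and we work in one connected component of the moduli space of marked deformations of $X$. We use the following known facts.

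\begin{enumerate}[i)]
\item The monodromy group has finite index in $O(H^2(X,\bZ))$. The locus where a given class is ample is connected. So is the locus where a given isotropic class is of type $(1,1)$ and lies in the closure of the positive cone. These are consequences of the global Torelli theorem; see~\cite{Markman,KV}.
\item There is a constant $M$, depending only on the deformation type, such that the K\"ahler cone is the whole positive cone unless some integral $(1,1)$-class $z$ has $-M\le q(z)<0$~\cite{AV15,AV20}.
\item Suppose that the space of stable maps of genus zero has dimension $2n-2$ at a nonconstant map $f$. Then $f$ deforms over a neighborhood in the Hodge locus of its class. This is Ran's theorem; see~\cite{AV15,CMP}.
\end{enumerate}

An irreducible family of irreducible rational curves sweeping out a divisor consists of characteristic leaves of the divisor. So it has dimension $2n-2$, and $\sigma$ descends to a generically nondegenerate form on its parameter space.

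\begin{proof}[Proof of Theorem~\ref{thm-div}]
Let $h$ be the ample class. The lattice $h^\perp$ is indefinite of rank at least $5$, so it contains a primitive isotropic vector $u$. For a sufficiently divisible $k>0$, the Eichler transvection
\[
T(x)=x+k\,q(x,u)\,h-k\,q(x,h')\,u,\qquad h'=h+\tfrac k2q(h)u,
\]
is a monodromy operator. Choose a prime $p\equiv-1 \pmod{8\,M!\,q(h)}$. By quadratic reciprocity, $-a\,q(h)$ is not a square modulo $p$ for $1\le a\le M$.

Weak approximation on the isotropic quadric of $h'^\perp$ gives a primitive isotropic vector $L\perp h'$ which is proportional to $u$ modulo $p$ and has $q(L,u)<0$. Then $q(L,h)>0$. The class
\[
L'=-T(L)=-L-k\,q(L,u)\,h
\]
is isotropic, and $L+L'$ is a positive multiple of $h$. Modulo $p$, the saturation of $\bZ h+\bZ L$ is spanned by $h$ and $u$. So it represents no integer in $[-M,-1]$.

Deform $(X,h)$ to $(X_0,h)$ with $\NS(X_0)_\bQ=\bQ L+\bQ L'$. By ii), $L$ and $L'$ span the nef cone. They define Lagrangian fibrations $\pi$ and $\pi'$ over $\bP^n$. The preimages of their discriminants are uniruled divisors~\cite{HO}, ruled by curves in the fibers. Let $c>0$ be minimal such that some divisor $D$ is swept out by irreducible rational curves of class $cL$. Define $c'$ and $D'$ likewise for $L'$.

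We claim that $c=c'$. By iii), the curves of class $cL$ deform along the Hodge locus of $L$, and they still sweep out a divisor. Now use i) and the properness of relative cycle spaces. Every deformation on which $L$ lies in the closure of the positive cone has a divisor covered by unions of rational curves of total class $cL$. The complex conjugate of $X_0$ lies on a twistor line through $X_0$, and on it $T(L)=-L'$ lies in the closure of the positive cone. Hence $X_0$ has a divisor covered by unions of rational curves of total class $cL'$. All their components are contracted by $\pi'$, so $c'\le c$. The reverse inequality follows by symmetry.

Smooth fibers contain no rational curves, so $[D]$ and $[D']$ are positive multiples of $L$ and $L'$. Hence the curves $C$ ruling $D$ meet $D'$. Consider the variety of triples $(C,x,C')$, where $C,C'$ belong to the compactified rulings and $x\in C\cap C'$. Let $I$ be a component dominating the first ruling. The two descended symplectic forms have the same pullback to $I$. So $I$ dominates the second ruling too, and the two projections have the same general fibers. Since $C\cap C'$ is finite, $\dim I=2n-2$.

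A general point of $I$ gives a stable map $f$ with two components, of class $c(L+L')\in\bQ h$. Suppose that $f$ lies on a component of the space of stable maps whose general member has irreducible domain. That component contains $I$. It sweeps out an irreducible subvariety containing $D\cup D'$, which must be $X_0$. This is impossible, since $X_0$ is not uniruled. So the space of stable maps has dimension $2n-2$ at $f$.

By iii), $f$ deforms to all small deformations of $(X_0,h)$. By semicontinuity, the deformed curves sweep out a divisor. On a very general polarized deformation the Picard number is one, so this divisor has class proportional to $h$. By i), we may specialize it to $X$. The limit is an effective divisor with uniruled components, and it is contained in $S_1X$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AV15} E. Amerik, M. Verbitsky, \emph{Rational curves on hyperk\"ahler manifolds}, IMRN (2015).
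\bibitem{AV20} E. Amerik, M. Verbitsky, \emph{Collections of orbits of hyperplane type in homogeneous spaces, homogeneous dynamics, and hyperk\"ahler geometry}, IMRN (2020).
\bibitem{BS} B. Bakker, C. Schnell, \emph{A Hodge-theoretic proof of Hwang's theorem on base manifolds of Lagrangian fibrations}, arXiv:2311.08977.
\bibitem{CMP} F. Charles, G. Mongardi, G. Pacienza, \emph{Families of rational curves on holomorphic symplectic varieties and applications to zero-cycles}, Compos. Math. 160 (2024).
\bibitem{EM} P. Engel, M. Mauri, \emph{Hyperk\"ahler SYZ conjecture}, arXiv:2610.12277.
\bibitem{Hwang} J.-M. Hwang, \emph{Base manifolds for fibrations of projective irreducible symplectic manifolds}, Invent. Math. 174 (2008).
\bibitem{HO} J.-M. Hwang, K. Oguiso, \emph{Characteristic foliation on the discriminant hypersurface of a holomorphic Lagrangian fibration}, Amer. J. Math. 131 (2009).
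\bibitem{Kal} D. Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. 600 (2006).
\bibitem{KV} L. Kamenova, M. Verbitsky, \emph{Families of Lagrangian fibrations on hyperk\"ahler manifolds}, Adv. Math. 260 (2014).
\bibitem{Kollar} J. Koll\'ar, \emph{Higher direct images of dualizing sheaves I, II}, Ann. of Math. 123 and 124 (1986).
\bibitem{LM} C. Lange, M. A. Mikha\^ilova, \emph{Classification of finite groups generated by reflections and rotations}, Transform. Groups 21 (2016); arXiv:1509.06922.
\bibitem{Lin} H.-Y. Lin, \emph{Lagrangian constant cycle subvarieties in Lagrangian fibrations}, arXiv:1510.01437.
\bibitem{LinKum} H.-Y. Lin, \emph{On the Chow group of zero-cycles of a generalized Kummer variety}, arXiv:1507.05155.
\bibitem{Markman} E. Markman, \emph{A survey of Torelli and monodromy results for holomorphic-symplectic varieties}, in Complex and Differential Geometry, Springer (2011).
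\bibitem{Mat00} D. Matsushita, \emph{Equidimensionality of Lagrangian fibrations on holomorphic symplectic manifolds}, Math. Res. Lett. 7 (2000).
\bibitem{Mat05} D. Matsushita, \emph{Higher direct images of dualizing sheaves of Lagrangian fibrations}, Amer. J. Math. 127 (2005).
\bibitem{MPP} G. Mongardi, G. Pacienza, L. Pertusi, \emph{$0$-cycles and sheaves on abelian surfaces}, arXiv:2607.16364.
\bibitem{Nam} Y. Namikawa, \emph{A note on symplectic singularities}, arXiv:math/0101028.
\bibitem{OAI1} OpenAI, \emph{Projective-space bases of Lagrangian fibrations}, preprint (2026), github.com/openai/math.
\bibitem{OAI2} OpenAI, \emph{The strong hyperk\"ahler SYZ conjecture}, preprint (2026), github.com/openai/math.
\bibitem{Riess} U. Rie\ss, \emph{On Beauville's conjectural weak splitting property}, IMRN (2016).
\bibitem{Schnell} C. Schnell, \emph{Hodge theory and Lagrangian fibrations on holomorphic symplectic manifolds}, arXiv:2303.05364.
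\bibitem{SYZ} J. Shen, Q. Yin, X. Zhao, \emph{Derived categories of K3 surfaces, O'Grady's filtration, and zero-cycles on holomorphic symplectic varieties}, arXiv:1705.06953.
\bibitem{Varvak} E. Varvak, \emph{The Mumford--Tate group of a very general Lagrangian fiber}, arXiv:2610.02481.
\bibitem{Voisin} C. Voisin, \emph{Remarks and questions on coisotropic subvarieties and $0$-cycles of hyper-K\"ahler varieties}, arXiv:1501.02984.
\bibitem{Zucker} S. Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. 109 (1979).
\bibitem{b2} \emph{The second Betti number of hyperk\"ahler manifolds in high dimensions}, arXiv:2612.20935.
\end{thebibliography}

\end{document}
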